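# The Chebyshev–Frobenius homomorphism for all semisimple groups and all 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the Chebyshev–Frobenius homomorphism of skein modules for every semisimple group, every root of unity and every oriented 3-manifold, over any field. For $SL_n$ this proves the Frobenius conjecture of Bonahon and Higgins for the skein algebra itself, with no markings and no quotient. We also classify the central threading polynomials for every semisimple group. The main tool is a Hopf trace formula for ribbon graphs coloured by chain complexes.

## 1. Introduction

### 1.1 Previous results

Lê [Lê] proves two theorems about the Kauffman bracket skein module $\mathcal S_\xi(M)$.

* If $\xi^4$ has order $N$, threading the Chebyshev polynomial $T_N$ along links defines a map $\mathcal S_{\xi^{N^2}}(M)\to\mathcal S_\xi(M)$. This was first proved by Bonahon and Wong [BW]; see also [BL, HT].
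* Non-constant central polynomials exist only at roots of unity. They are the polynomials in $T_m$, where $m$ is the order of $\xi^2$.

These concern $SL_2$. For other groups, the best results I know are the following.

* Bonahon and Higgins [BH] proved that certain $SL_n$ analogues of $T_N$ are central, under a restriction on the root of unity. They conjectured that threading them defines a homomorphism of skein algebras.
* Higgins [Hi] constructed the homomorphism for $SL_3$ and all 3-manifolds, at orders coprime to 6. See also [KW].
* Kim, Lê and Wang [KLW] constructed it for $SL_n$ when every component of $M$ has a boundary marking, and proved the threading formula when $[n]_q!\ne0$. For unmarked surfaces and general $n$, their map is defined on a quotient, the projected skein algebra.
* For $G_2$, the paper [B+] classifies the transparent polynomials when the order of $q^2$ is coprime to 3, and asks for the homomorphism.
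* For $PGL_2$, the paper [H+] classifies the transparent polynomials. It constructs the expected homomorphism for the torus and the three-punctured sphere.

Ganev, Jordan and Safronov [GJS] apply Lusztig's Frobenius functor to quantum character varieties, which are built from *all* modules over the quantum group. Links and webs see only *tilting* modules, and the Frobenius functor does not preserve these. We remove this obstacle.

### 1.2 Setting

Let $k$ be a field. A *datum* $\mathsf G$ consists of:

* a connected semisimple group $G$, with character lattice $X$, root lattice $Q$ and Weyl group $W$;
* a $W$-invariant positive definite form $(\,,):X\times X\to\mathbb Z$, with $(\alpha,\alpha)$ even for all roots $\alpha$;
* a parameter $\xi\in k^\times$;
* a character $s:X/Q\to\{\pm1\}$, which records a sign convention.

Put $q_\alpha=\xi^{(\alpha,\alpha)/2}$. For $SL_n$ we use $n$ times the usual form, so $q_\alpha=q=\xi^n$.

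Let $\mathcal A=\mathcal A(\mathsf G)$ be the ribbon category of finite-dimensional $X$-graded modules over Lusztig's divided power quantum group (§3). Let $\mathcal T\subset\mathcal A$ be the subcategory of tilting modules. For an oriented 3-manifold $M$, put
$$\mathcal S(\mathsf G;M)=\mathrm{Sk}_{\mathcal T}(M),$$
the skein module of $\mathcal T$-coloured ribbon graphs. For $SL_2$ with $s=1$ this is the Kauffman bracket module $\mathcal S_\xi(M)$. For $SL_n$ it is the web skein module of [BH] (§7).

The characters of the indecomposable tilting modules $T(\lambda)$ form a basis of $k[X]^W$. For $f=\sum c_\lambda\operatorname{ch}T(\lambda)$ and a framed oriented knot $K$, the *threading* of $f$ along $K$ is
$$K^f=\sum c_\lambda K_{T(\lambda)},$$
where $K_Y$ denotes $K$ coloured by $Y$. Tensor products correspond to parallel copies, so this agrees with the usual threading of polynomials.

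If $x_1,x_2$ are skeins in disjoint open subsets of $M$, write $x_1\cup x_2$ for their union. A family of linear maps between skein modules, one for each $M$, is *local* if it commutes with $\cup$ and with orientation-preserving embeddings. A local family gives algebra homomorphisms for thickened surfaces.

Put
$$X^\perp=\{\lambda\in X:\xi^{2(\lambda,\mu)}=1\text{ for all }\mu\in X\}.$$
If $\xi$ is a root of unity, let $\ell_\alpha$ be the order of $q_\alpha^2$, and put
$$X^*=\{\lambda\in X:\langle\lambda,\alpha^\vee\rangle\in\ell_\alpha\mathbb Z\text{ for all roots }\alpha\}.$$
Lusztig's *dual datum* $\mathsf G^*$ has lattice $X^*$, roots $\ell_\alpha\alpha$, and the same form, $\xi$ and $s$. Let $Q^*$ be its root lattice. The identity $\xi^{2(\lambda,\alpha)}=q_\alpha^{2\langle\lambda,\alpha^\vee\rangle}$ gives
$$Q^*\subset X^\perp\subset X^*,\qquad \xi^{2(X^*,Q)}=1.\tag{1}$$

### 1.3 New results

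**Theorem 1.** *Let $\mathsf G$ be any datum with $\xi$ a root of unity. There is a local family of linear maps*
$$\Phi:\mathcal S(\mathsf G^*;M)\to\mathcal S(\mathsf G;M),$$
*defined for all oriented 3-manifolds $M$, with the following properties.*

*(a) A link with components $K_j$ coloured by $V_j$ is sent to $\bigcup_jK_j^{\operatorname{ch}V_j}$, where $\operatorname{ch}V_j\in k[X^*]^W\subset k[X]^W$.*

*(b) Let $\Gamma,\Gamma'$ be disjoint graphs for $\mathsf G^*$ and $\mathsf G$. Suppose an edge of $\Gamma$ has all weights in $\lambda+Q^*$, and an edge of $\Gamma'$ has all weights in $\mu+Q$. Changing a crossing of these edges from negative to positive multiplies $\Phi(\Gamma)\cup\Gamma'$ by $\xi^{2(\lambda,\mu)}$.*

*(c) If $\operatorname{char}k=0$ and $M$ is a handlebody, for example a thickened punctured surface, then $\Phi$ is injective.*

Suppose all $\ell_\alpha$ equal one number $N$, as happens for simple simply laced groups. Restricting to the sublattice $NX\subset X^*$ and rescaling gives
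$$\Phi:\mathcal S(G,\xi^{N^2},s^N;M)\to\mathcal S(G,\xi,s;M),\qquad K^f\mapsto K^{\psi^Nf},\tag{2}$$
where $\psi^N(e^\lambda)=e^{N\lambda}$. For $SL_2$ this is the Bonahon–Wong homomorphism. In general $\Phi$ can change the Dynkin type. For example, at suitable even orders it maps $Spin(2n+1)$ skeins to $Sp(2n)$ skeins.

Following [Lê], call $f$ *transparent* if, in every $M$, the skein $K^f\cup\Gamma'$ is unchanged when $K$ passes through an edge of a graph $\Gamma'$.

**Theorem 2.** *Let $\mathsf G$ be any datum, with $\xi\in k^\times$ arbitrary. For $f\in k[X]^W$ the following are equivalent.*

1. *$f$ is transparent.*
2. *Threading $f$ along all components of any link in any thickened oriented surface gives a central element.*
3. *$K^f$ is central for one essential simple closed curve $K$ on the closed torus.*
4. *$f\in k[X^\perp]^W$.*

Both theorems rest on the following one.

**Theorem 3.** *For every datum there is a local family of retractions $\pi:\mathrm{Sk}_{\mathcal A}(M)\to\mathrm{Sk}_{\mathcal T}(M)$ of the natural maps $\mathrm{Sk}_{\mathcal T}(M)\to\mathrm{Sk}_{\mathcal A}(M)$, such that $\pi(K_V)=K^{\operatorname{ch}V}$ for every $V\in\mathcal A$.*

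To build $\pi$, we replace each colour by a complex of tilting modules and take an Euler characteristic. For example, for $SL_2$ and $N\ge2$, the Frobenius twist of the vector representation is the cohomology of a complex $T(N-2)\to T(N)\to T(N-2)$. Its Euler characteristic is $T_N$. The observation that threading polynomials are characters of Frobenius twists is already used in [KLW].

We do not treat stated skein modules or coefficient rings other than fields, and we do not determine the whole centre of a skein algebra.

## 2. A Hopf trace formula for skein modules

### 2.1 Conventions

Let $\mathcal C$ be a $k$-linear ribbon category. A $\mathcal C$-graph is a ribbon graph with edges coloured by objects and coupons labelled by morphisms [Tu, Ch. I]. The space $\mathrm{Sk}_{\mathcal C}(M)$ is spanned by isotopy classes of closed $\mathcal C$-graphs in $M$, subject to two relations:

* linearity in each coupon;
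* the part of a graph inside a cube may be replaced by one coupon labelled by its Reshetikhin–Turaev value.

Linear ribbon functors induce local families of maps, and equivalences induce isomorphisms. We recall a standard fact.

**Lemma 4.** *Let $\mathcal B\subset\mathcal C$ be a full ribbon subcategory such that every object of $\mathcal C$ is a summand of a finite direct sum of objects of $\mathcal B$. Then $\mathrm{Sk}_{\mathcal B}(M)\to\mathrm{Sk}_{\mathcal C}(M)$ is an isomorphism.*

*Proof.* On each edge, of colour $Y$, write $1_Y=\sum_a i_ap_a$ with $p_a:Y\to B_a$, $i_a:B_a\to Y$ and $B_a\in\mathcal B$. Absorb $i_a$ and $p_a$ into the coupons at the ends of the edge, after giving each circle an identity coupon. This produces a sum of $\mathcal B$-graphs.

Two choices give the same skein: insert both decompositions and slide the $\mathcal B$-morphisms $p'_bi_a$ to either end of the edge. The construction respects the cube relation, because the decompositions on edges inside the cube sum to identities. It is inverse to the natural map. ∎

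### 2.2 Complexes

In this subsection $\mathcal T$ is any additive $k$-linear ribbon category. Consider three categories:

* $\mathrm{Gr}$, of bounded graded objects of $\mathcal T$ and degree-preserving maps;
* $\mathrm{Ch}$, of bounded cochain complexes and chain maps;
* $K^b(\mathcal T)$, the quotient of $\mathrm{Ch}$ by null-homotopic maps.

All three are ribbon categories. The braiding on $C^i\otimes D^j$ is $(-1)^{ij}$ times that of $\mathcal T$, and the twist is taken degree by degree. The functors $\mathrm{Ch}\to\mathrm{Gr}$ and $\mathrm{Ch}\to K^b(\mathcal T)$ are ribbon functors.

**Proposition 5.** *There is a local family $\chi:\mathrm{Sk}_{K^b(\mathcal T)}(M)\to\mathrm{Sk}_{\mathcal T}(M)$ which fixes every $\mathcal T$-graph and satisfies*
$$\chi(K_C)=\sum_i(-1)^iK_{C^i}.\tag{3}$$

*Proof.* **Step 1: graded objects.** Let $\mathcal L$ be the category of graded lines $k_i$, $i\in\mathbb Z$, with the Koszul symmetry and trivial twist. The line $k_i$ has dimension $(-1)^i$.

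The objects of $\mathrm{Gr}$ concentrated in one degree form a full ribbon subcategory $\mathrm{Gr}_0$. Its objects are the $k_i\otimes Y$ with $Y\in\mathcal T$. Its morphism spaces and structure maps are tensor products of those of $\mathcal L$ and $\mathcal T$. By Lemma 4, $\mathrm{Sk}_{\mathrm{Gr}}(M)=\mathrm{Sk}_{\mathrm{Gr}_0}(M)$.

Let $\Gamma$ be a $\mathrm{Gr}_0$-graph. If the degrees fail to balance at a coupon, that coupon is zero, and we set $\chi(\Gamma)=0$. Otherwise $\Gamma$ determines a $\mathcal T$-graph $|\Gamma|$ and an $\mathcal L$-graph whose coupons are the canonical identifications of lines.

In a symmetric category with duals, a closed abstract diagram has a scalar value, which involves no embedding or framing. Let $\sigma(\Gamma)=\pm1$ be the value of this $\mathcal L$-graph, and define
$$\chi(\Gamma)=\sigma(\Gamma)\,|\Gamma|.$$
The Reshetikhin–Turaev value of the part of $\Gamma$ in a cube is the tensor product of its values in $\mathcal L$ and in $\mathcal T$. Hence $\chi$ respects the skein relations.

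We obtain a local family $\chi:\mathrm{Sk}_{\mathrm{Gr}}(M)\to\mathrm{Sk}_{\mathcal T}(M)$ which fixes $\mathcal T$-graphs and satisfies (3). By forgetting differentials, it is also defined on $\mathrm{Sk}_{\mathrm{Ch}}(M)$.

Let $\mathbb L=k_{-1}\otimes\mathbf 1$ be the unit object placed in degree $-1$. We will use the following property.

> $(\ast)$ The value of $\chi$ is unchanged if an edge coloured $\mathbb L$ is replaced by any other framed arc with the same ends.

Indeed, $\sigma$ depends only on the abstract graph. In $|\Gamma|$ the edge has colour $\mathbf 1$, so it can be erased.

**Step 2: differentials as coupons.** Since $(\mathbb L\otimes C)^i=C^{i+1}$, the differential of a complex $C$ is a morphism $\delta_C:C\to\mathbb L\otimes C$ in $\mathrm{Gr}$. With $c$ denoting the braiding, the Leibniz rule reads
$$\delta_{C\otimes D}=\delta_C\otimes1_D+(c_{C,\mathbb L}\otimes1_D)(1_C\otimes\delta_D).\tag{4}$$
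A chain map $\varphi:C\to D$ satisfies
$$(1_{\mathbb L}\otimes\varphi)\,\delta_C-\delta_D\,\varphi=0.\tag{5}$$

A homotopy from $C$ to $D$ is a morphism $h:\mathbb L\otimes C\to D$ in $\mathrm{Gr}$. We have $h\delta_C=hd$ and $\delta_Dh=1_{\mathbb L}\otimes dh$. Since $\dim\mathbb L=-1$,
$$hd+dh=h\,\delta_C-\operatorname{tr}_{\mathbb L}(\delta_D\,h),\tag{6}$$
where $\operatorname{tr}_{\mathbb L}$ closes up the $\mathbb L$-strand.

**Step 3: homotopy invariance.** The functor $\mathrm{Ch}\to K^b(\mathcal T)$ is full and bijective on objects. So $\mathrm{Sk}_{K^b(\mathcal T)}(M)$ is the quotient of $\mathrm{Sk}_{\mathrm{Ch}}(M)$ by the graphs having a null-homotopic coupon. Let $\Gamma$ be such a graph, with a coupon $v_0$ labelled $hd+dh$. We must show that $\chi(\Gamma)=0$.

We may assume that $M$ is connected. After inserting identity, evaluation and coevaluation coupons, we may also assume that every edge runs from the top of a coupon to the bottom of a coupon. Then each edge is an output exactly once and an input exactly once.

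For an edge $e$, form a $\mathrm{Gr}$-graph $\Gamma_e$ as follows. Relabel $v_0$ by $h$, which gives it an extra input $\mathbb L$. Insert a coupon $\delta$ on $e$, which has an extra output $\mathbb L$. Join these two ends by an arc coloured $\mathbb L$. By $(\ast)$, the skein $a_e=\chi(\Gamma_e)$ depends neither on the arc nor on the position of $\delta$ along $e$.

For a coupon $v$, put
$$b_v=\sum_{e\text{ input of }v}a_e-\sum_{e\text{ output of }v}a_e.$$

Suppose $v\neq v_0$ is labelled by $\varphi:C\to D$. Relabel $v_0$ by $h$, relabel $v$ by the left side of (5), and join the two $\mathbb L$-ends. Expanding $\delta_C$ and $\delta_D$ by (4) and using $(\ast)$, we see that $\chi$ of this graph is $b_v$. Hence $b_v=0$ by (5).

At $v_0$, expanding the right side of (6) in the same way gives $\chi(\Gamma)=b_{v_0}$. Therefore
$$\chi(\Gamma)=\sum_vb_v=\sum_e(a_e-a_e)=0.\qquad∎$$

For a circle with one coupon, Step 3 is the classical Hopf trace formula.

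## 3. Quantum groups and the proof of Theorem 3

Let $\dot U$ be Lusztig's modified quantum group over $k$ for the root datum of $G$, with $i\cdot j=(\alpha_i,\alpha_j)$ and $v=\xi$. Then $\mathcal A$ is its category of finite-dimensional unital modules. We quote three standard results.

**(Q1) Ribbon structure** ([Lu, Chs. 32, 37, 41], [Ja, Ch. 8], [Sa]). The braiding is $c=P\,\Omega\,\Theta$. Here $P$ is the flip, $\Omega$ acts on $V_\lambda\otimes V'_\mu$ by $\xi^{(\lambda,\mu)}$, and $\Theta$ is an ordered product
$$\Theta=\prod_{\alpha>0}\ \sum_{r\ge0}\kappa_{\alpha,r}\prod_{j=1}^r(q_\alpha^j-q_\alpha^{-j})\;F_\alpha^{(r)}\otimes E_\alpha^{(r)}.\tag{7}$$
Each $\kappa_{\alpha,r}$ is a signed power of $q_\alpha$, and $\kappa_{\alpha,0}=1$. On every module, Lusztig's braid operators conjugate $E_\alpha^{(r)},F_\alpha^{(r)}$ to $E_i^{(r)},F_i^{(r)}$ for a simple root $\alpha_i\in W\alpha$.

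The twist of $V$ is the partial trace of $c_{V,V}$ over the first factor, weighted on $V_\lambda$ by
$$g(\lambda)=s(\lambda)\prod_{\alpha>0}(-q_\alpha)^{\langle\lambda,\alpha^\vee\rangle}.\tag{8}$$
The choice $s_0(\lambda)=(-1)^{\langle\lambda,2\rho^\vee\rangle}$ gives the usual ribbon structure. The choice $s=1$ gives that of [ST], which matches the Kauffman bracket.

**(Q2) Tilting modules** ([AP, Pa, Ri], with Kempf vanishing for arbitrary $k$ and $\xi$ from [RH]). A module is tilting if it has both a Weyl and a dual Weyl filtration. The category $\mathcal T$ is closed under sums, summands, duals and tensor products. Moreover $\operatorname{Ext}^i_{\mathcal A}(T,T')=0$ for $T,T'\in\mathcal T$ and $i>0$.

The indecomposable tilting modules $T(\lambda)$ are indexed by dominant weights. The weight $\lambda$ occurs once in $T(\lambda)$, and all its other weights are lower.

**(Q3) Quantum Frobenius** ([Lu, 35.1.9–35.1.10]; see [Len, Ne] for the few small orders excluded there). Let $\xi$ be a root of unity, and let $\dot U^*$ be the algebra of $\mathsf G^*$. There is a surjective homomorphism $\dot U\to\dot U^*$, compatible with coproducts, such that
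$$E_i^{(r)}1_\lambda\mapsto\begin{cases}E_i^{(r/\ell_{\alpha_i})}1_\lambda&\text{if }\ell_{\alpha_i}\mid r\text{ and }\lambda\in X^*,\\0&\text{otherwise,}\end{cases}$$
and likewise for $F_i^{(r)}$. These formulas preserve the integral forms over the cyclotomic integers, so they apply over every $k$.

Pullback gives a monoidal functor $\mathrm{Fr}:\mathcal A(\mathsf G^*)\to\mathcal A(\mathsf G)$ which preserves the underlying $X$-graded spaces.

**Proof of Theorem 3.** We first recall why $K^b(\mathcal T)\to D^b(\mathcal A)$ is an equivalence (compare [Ha, BBM]). It is fully faithful by the Ext-vanishing in (Q2) and induction on the lengths of complexes. Its essential image is therefore a triangulated subcategory.

The module $T(\lambda)$ contains the simple module of highest weight $\lambda$ once as a composition factor, and its other factors have lower highest weights. By induction the image contains every simple module, so it is all of $D^b(\mathcal A)$.

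Let $\mathcal R\subset K^b(\mathcal T)$ be the full subcategory of complexes with cohomology only in degree 0. It follows that $H^0:\mathcal R\to\mathcal A$ is an equivalence.

By the Künneth theorem over $k$, the category $\mathcal R$ is closed under tensor products and duals, and $H^0$ is monoidal. It preserves braidings and twists, because these are natural in $\mathcal A$. Thus $H^0$ is a ribbon equivalence. Define $\pi$ as the composite
$$\mathrm{Sk}_{\mathcal A}(M)\xrightarrow{(H^0)^{-1}}\mathrm{Sk}_{\mathcal R}(M)\to\mathrm{Sk}_{K^b(\mathcal T)}(M)\xrightarrow{\ \chi\ }\mathrm{Sk}_{\mathcal T}(M).$$
This family is local and fixes $\mathcal T$-graphs.

If $C\in\mathcal R$ and $H^0C=V$, then $\operatorname{ch}V=\sum(-1)^i\operatorname{ch}C^i$. So (3) gives $\pi(K_V)=K^{\operatorname{ch}V}$. ∎

## 4. Construction of the Frobenius map

That $\mathrm{Fr}$ is braided is known [Ne]. We include the argument, since we also need the twist and the braiding with arbitrary modules.

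**Lemma 6.** *For $V\in\mathcal A(\mathsf G^*)$ and $Y\in\mathcal A(\mathsf G)$, the operator $\Theta$ is the identity on $\mathrm{Fr}V\otimes Y$ and on $Y\otimes\mathrm{Fr}V$. Moreover, $\mathrm{Fr}$ is a ribbon functor.*

*Proof.* In (7), the coefficient vanishes for $r\ge\ell_\alpha$. For $0<r<\ell_\alpha$, the operators $E^{(r)}_\alpha$ and $F_\alpha^{(r)}$ vanish on $\mathrm{Fr}V$, because their conjugates $E_i^{(r)}$ and $F_i^{(r)}$ do. This proves the first claim.

The parameters of $\mathsf G^*$ are $q^*_\alpha=q_\alpha^{\ell_\alpha^2}=\pm1$. So $\Theta=1$ for $\mathsf G^*$ too, and both braidings equal $P\Omega$.

Consequently the twists of $\mathrm{Fr}V$ and $V$ act on the weight $\lambda$ by $\xi^{(\lambda,\lambda)}g(\lambda)$ and $\xi^{(\lambda,\lambda)}g^*(\lambda)$, where $g^*$ is (8) for $\mathsf G^*$. Since $\langle\lambda,\alpha^\vee\rangle=\ell_\alpha\langle\lambda,(\ell_\alpha\alpha)^\vee\rangle$, it suffices to check that
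$$(-q_\alpha)^{\ell_\alpha}=-q_\alpha^{\ell_\alpha^2}.$$
If $\ell_\alpha$ is odd, this follows from $q_\alpha^{\ell_\alpha}=\pm1$. If $\ell_\alpha$ is even, then $q_\alpha^{\ell_\alpha}=-1$ and both sides equal $-1$. ∎

**Proof of Theorem 1(a),(b).** By Lemma 6, $\mathrm{Fr}$ induces a local family $\mathcal S(\mathsf G^*;M)\to\mathrm{Sk}_{\mathcal A}(M)$. Define
$$\Phi=\pi\circ\mathrm{Fr}.$$
Since $\operatorname{ch}\mathrm{Fr}V=\operatorname{ch}V$, part (a) follows from Theorem 3 and locality.

For (b), locality gives $\Phi(\Gamma)\cup\Gamma'=\pi(\mathrm{Fr}\Gamma\cup\Gamma')$. By Lemma 6, the double braiding of the two edges is $\Omega^2$. By (1), this is the scalar $\xi^{2(\lambda,\mu)}$. So the crossing change formula holds in $\mathrm{Sk}_{\mathcal A}(M)$, and we apply $\pi$ to it. ∎

## 5. Proof of Theorem 2

The implications $1\Rightarrow2\Rightarrow3$ are immediate.

**$4\Rightarrow1$.** If $\xi$ is not a root of unity, then $X^\perp=0$ and $f$ is constant.

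Otherwise, by (1), $k[X^\perp]^W$ is spanned by the characters of the Weyl modules $V$ of $\mathsf G^*$ with highest weight in $X^\perp$. All weights of such a $V$ lie in $X^\perp$. By Lemma 6, the double braiding of $\mathrm{Fr}V$ with any module is the identity.

Thus $K_{\mathrm{Fr}V}\cup\Gamma'\in\mathrm{Sk}_{\mathcal A}(M)$ is unchanged when $K$ passes through $\Gamma'$. Applying $\pi$ shows that $\operatorname{ch}V$ is transparent.

**$3\Rightarrow4$.** Let $\mathbb T=\mathbb R^2/\mathbb Z^2$. We define a linear map
$$Z:\mathrm{Sk}_{\mathcal T}(\mathbb T\times I)\to k[H_1(\mathbb T;X)]$$
by a state sum.

Draw a graph on $\mathbb T$ as a union of *elementary pieces* (cups, caps, crossings and horizontal coupons), joined by segments transverse to the horizontal direction. As in the Reshetikhin–Turaev construction, a segment carries its colour or the dual, according to its direction. Each piece carries a linear map.

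A *state* assigns to each segment a vector from a fixed weight basis of its space. Its *amplitude* is the product of the corresponding matrix entries of all pieces.

Each piece preserves total weight. So in a state of nonzero amplitude, the segments, directed upward and multiplied by their weights, form an $X$-valued 1-cycle $z$. Let $Z$ be the sum over states of the amplitude times $e^{[z]}$.

Every skein relation, and every move relating diagrams of isotopic graphs [Tu, Ch. I], can be performed in a small rectangle. Fix the state outside that rectangle. This fixes $[z]$, and the sum over the states inside is a matrix entry of the Reshetikhin–Turaev value of the rectangle. Hence $Z$ is well defined.

After an orientation-preserving diffeomorphism, $K$ is the straight curve $a$ of direction $(1,1)$. Let $b$ be the straight curve of direction $(0,1)$. The diagrams of the products $a_Yb_{Y'}$ and $b_{Y'}a_Y$ have one crossing each, of opposite signs, and no cups or caps.

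Only diagonal entries of $(\Omega\Theta)^{\pm1}$ contribute to their state sums. Every non-identity term of $\Theta^{\pm1}$ changes the weights of both factors, so these entries are $\xi^{\pm(\lambda,\mu)}$. Writing $f=\sum f_\lambda e^\lambda$, we get
$$Z(a^fb_{Y'}-b_{Y'}a^f)=\pm\sum_{\lambda,\mu}f_\lambda\,\dim Y'_\mu\,\bigl(\xi^{(\lambda,\mu)}-\xi^{-(\lambda,\mu)}\bigr)\,e^{\lambda[a]+\mu[b]}.$$
The monomials on the right are distinct, because $[a],[b]$ is a basis of $H_1(\mathbb T;\mathbb Z)$.

Given $\mu\in X$, take $Y'=T(\mu^+)$, where $\mu^+$ is the dominant weight in $W\mu$. Then $\dim Y'_\mu=1$. If $a^f$ is central, it follows that $f_\lambda(\xi^{2(\lambda,\mu)}-1)=0$ for all $\lambda,\mu$. So $f$ is supported on $X^\perp$. ∎

## 6. Proof of Theorem 1(c)

Skein modules depend only on the interior of $M$. So we may take $M=(\mathbb R^2\setminus\{p_1,\dots,p_m\})\times I$, with $p_j=(j,-j)$.

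**Functionals.** Let $u=(u_1,\dots,u_m)\in\dot U^m$. Evaluate the diagram of an $\mathcal A$-graph from bottom to top as a composite of linear maps, with one modification. At the height of $p_j$, let $u_j$ act on the tensor product of the strands to the right of $p_j$. Call the resulting scalar $Z_u$.

This scalar respects all local moves and skein relations. It is also unchanged when an elementary piece moves past the height of $p_j$, because $u_j$ commutes with module maps. So $Z_u$ is a functional on $\mathrm{Sk}_{\mathcal A}(M)$. The same recipe defines $Z_u$ for graphs coloured by $\mathcal T$, $\mathrm{Gr}$ or $\mathrm{Ch}$.

We claim that
$$Z_u\circ\pi=Z_u.\tag{9}$$
For a $\mathrm{Gr}_0$-graph we have $Z_u(\Gamma)=\sigma(\Gamma)Z_u(|\Gamma|)$. Hence $Z_u=Z_u\circ\chi$ on $\mathrm{Sk}_{\mathrm{Gr}}(M)$, and so on $\mathrm{Sk}_{\mathrm{Ch}}(M)$.

If $\Gamma$ is a $\mathrm{Ch}$-graph with colours in $\mathcal R$, then $Z_u(\Gamma)$ is a composite of chain maps of complexes of vector spaces, starting and ending at $k$. It can be computed on cohomology. So $Z_u(\chi\Gamma)=Z_u(\Gamma)=Z_u(H^0\Gamma)$, which proves (9).

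**A spanning set.** In characteristic 0 the category $\mathcal A(\mathsf G^*)$ is semisimple, because all $q_\alpha^*=\pm1$ [Lu, §33.2]. In particular all its objects are tilting.

Consider the vertical ray going up from each $p_j$. Decompose the tensor product of the strands crossing each ray into simple modules, and evaluate the rest of the graph, which lies in a ball. This writes any $x\in\mathcal S(\mathsf G^*;M)$ as a finite sum
$$x=\sum_{\mathbf V}\Gamma(\mathbf V,\varphi_{\mathbf V})$$
over pairwise non-isomorphic tuples $\mathbf V=(V_1,\dots,V_m)$ of simple modules.

The graph $\Gamma(\mathbf V,\varphi_{\mathbf V})$ has a single coupon $\varphi_{\mathbf V}:\mathbf 1\to\bigotimes_j(V_j^*\otimes V_j)$, lying below the punctures. Its $j$-th pair of outputs is joined by a cap passing just above $p_j$. By (9),
$$Z_u(\Phi x)=Z_u(\mathrm{Fr}\,x)=\sum_{\mathbf V}\Bigl(\bigotimes_j\mathrm{ev}_{V_j}\circ(1\otimes u_j)\Bigr)(\varphi_{\mathbf V}).$$

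**Conclusion.** Since $\dot U\to\dot U^*$ is onto, $\mathrm{Fr}$ takes non-isomorphic simple modules to non-isomorphic absolutely simple modules. By the density theorem, $u_j$ can be chosen to act by arbitrary prescribed matrices on finitely many of them.

Every coordinate of every $\varphi_{\mathbf V}$ therefore equals $Z_u(\Phi x)$ for some $u$. If $\Phi x=0$, all $\varphi_{\mathbf V}$ vanish, and $x=0$. ∎

Some restriction on $M$ is needed in (c): a non-injective example for $PGL_2$ and the closed torus is given in [H+].

## 7. Web skein modules

Elias [El] proved that the $SL_n$ web category of [CKM] embeds fully faithfully in $\mathcal T$ for every $k$ and $q$, and that its additive Karoubi envelope is $\mathcal T$. By Lemma 4, the web skein module $\mathcal S^n_\xi(M)$ of [BH] is therefore $\mathcal S(SL_n,\xi,s_0;M)$, where $\xi=q^{1/n}$. Some conventions replace $\xi$ by $\xi^{-1}$, which does not affect the statements below.

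Let $e_i$ be the character of the $i$-th exterior power of the vector representation. The polynomials $\widehat P^{(N,i)}$ of [BH] are defined by
$$\psi^N(e_i)=\widehat P^{(N,i)}(e_1,\dots,e_{n-1}).$$

**Corollary 7.** *Let $n\ge2$, let $\xi$ be any root of unity, and let $N$ be the order of $q^2=\xi^{2n}$. For every oriented 3-manifold $M$ there is a linear map*
$$\mathcal S^n_{\xi^{N^2}}(M)\to\mathcal S^n_\xi(M)$$
*which, on links, threads $\widehat P^{(N,i)}$ along each component of weight $i$. If $n$ and $N$ are both even, the source carries the sign convention $s=1$.*

*For thickened surfaces this is an algebra homomorphism. Its image is central if $\xi^{2N}=1$.*

*Proof.* This is (2). We have $s_0^N=s_0$ unless $n$ and $N$ are both even, in which case $s_0^N=1$. If $\xi^{2N}=1$, then $NX\subset X^\perp$, and Theorem 1(b) gives centrality. ∎

If the order of $\xi$ is coprime to $2n$, then that order is $N$, and $\xi^{N^2}=\xi^{2N}=1$. This case of Corollary 7 is the Frobenius conjecture of [BH].

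Theorem 2 also shows that $\widehat P^{(m,i)}$ is transparent whenever $\xi^{2m}=1$. This removes the hypothesis "$q^{2j}\ne1$ for $2\le j\le n/2$" from Theorems 1 and 2 of [BH].

Lemma 4 transfers our results in the same way to any web category whose additive Karoubi envelope is $\mathcal T$. An example is Kuperberg's $Sp(4)$ category when $q+q^{-1}\neq0$ [Bo].

Finally, take $G_2$ with its usual form, and suppose the order $N$ of $q^2$ is divisible by 3. These are the orders excluded from the classification in [B+]. Here $X^\perp$ is $N/3$ times the lattice spanned by the long roots. By Theorem 2, the transparent polynomials for the tilting skein module are exactly the polynomials in
$$\sum_{\alpha\text{ short}}e^{N\alpha}\qquad\text{and}\qquad\sum_{\beta\text{ long}}e^{N\beta/3}.$$
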